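\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lra}{\leftrightarrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Var}{Var}
\newcommand{\lead}[1]{\medskip\noindent{\em #1}}
\begin{document}
\begin{center}
\Large {\bf EXACT FINITE SIZE SCALING FUNCTIONS FOR PERCOLATION IN SEVEN AND MORE DIMENSIONS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm} \centerline{\bf Abstract} \bigskip

For sufficiently spread-out bond percolation on $L^d$ sites with free boundaries and $d\ge7$, we prove the leading asymptotics, amplitudes included, of the largest cluster and the second moment along all lines $p-p_c\propto 1/L^2$ but one. The largest cluster is a constant times $L^4\ln L$ below the exceptional line and a constant times $L^{d-2}$ above it. On both sides the second moment is a constant times $L^2$. The constants are given by nonlinear Dirichlet problems in the cube.

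\vspace{0.8cm}

Six dimensions play for percolation the role that four play for the Ising model. Above them the bulk exponents are those of mean-field theory, but the dependence on the sample size $L$ is sensitive to the boundary and to the direction in which $(p,1/L^2)$ approaches $(p_c,0)$.

Zekri \cite{Z}, following work on the five-dimensional Ising model, simulated site percolation for $d=7$. He fitted the largest cluster to $L^D$ and the second moment, without the largest cluster, to $L^{D'}$. For $p-p_c=-1/L^2$, $0$ and $1/L^2$ he found $D=4.2$, $4.2$, $5$ and $D'=2$, $1.8$, $2$. Aizenman \cite{A} had shown, for bulk boundary conditions and assuming the mean-field two-point function, that the largest cluster at $p_c$ lies between the orders $L^4$ and $L^4\ln L$. On the torus its order is $L^{2d/3}$ and the scaling limit is known \cite{HH,BN}. For free boundaries, scaling arguments and simulations predict a pseudocritical point shifted by order $1/L^2$ \cite{KB}. Gu, Hutchcroft and Li \cite{GHL} proved a shift of this order for the threshold of high-dimensional slabs. Blanc-Renaudie and Hutchcroft \cite{BH} proved that a single critical cluster converges to the super-Brownian excursion (see also Ref.~\cite{CCHS}).

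We start from Ref.~\cite{BH}, which describes clusters of size of order $L^4$ at $p_c$. The largest cluster in a box lies outside this range: it comes either from a deviation whose probability is a power of $1/L$, or from the merging of about $L^{d-6}$ such clusters. We treat both cases.

Let $d>6$. Two sites of $\Z^d$ are adjacent, $x\sim y$, if $0<\|x-y\|_1\le R$, and bonds are open independently with probability $p$. We assume three properties of the critical point, (H1)--(H3) below. They are known for every $d\ge7$ if $R$ is large, and for $R=1$ if $d$ is large. Property (H3) also defines three positive lattice constants $a,b,q$. Let $\cC_1,\cC_2,\dots$ be the clusters, in decreasing order of size, of the graph induced on $\Lambda=\Lambda_L=\Z^d\cap[-L/2,L/2]^d$, where $L$ is real. We put
\[
p=p_c\Big(1+\frac{a\lambda}{L^2}\Big),\qquad \chi_L=L^{-d}\sum_{i\ge2}|\cC_i|^2,\qquad Q=\big(-\tfrac12,\tfrac12\big)^d,\qquad\lambda_1=d\pi^2 .
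\]
The real number $\lambda$ labels the direction, and $\lambda_1$ is the lowest Dirichlet eigenvalue of $Q$.

\begin{theorem}
For fixed $\lambda$ and $L\to\infty$, with convergence in probability,
\begin{subequations}
\begin{align}
&(\lambda<\lambda_1)\,;&& \frac{|\cC_1|}{L^4\ln L}\to\frac{(d-6)\,b}{\kappa(\lambda)},\label{1a}\\
&(\lambda>\lambda_1)\,;&& \frac{|\cC_1|}{L^{d-2}}\to q\int_Q u_\lambda,\label{1b}\\
&(\lambda>\lambda_1)\,;&& P\big(|\cC_2|\le C_\lambda L^4\ln L\big)\to1\quad\text{for some }C_\lambda<\infty,\label{1c}\\
&(\lambda\ne\lambda_1)\,;&& \frac{\chi_L}{L^2}\to bq\int_Q(-\Delta-\lambda+2u_\lambda)^{-1}1 .\label{1d}
\end{align}
\end{subequations}
Here all functions are continuous on $\bar Q$ and vanish on $\partial Q$. For $\lambda\le\lambda_1$ we set $u_\lambda=0$, and for $\lambda>\lambda_1$ it is the unique positive solution of
\begin{equation}\label{kpp}
-\Delta u=\lambda u-u^2 .
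\end{equation}
The number $\kappa(\lambda)\in(0,(\lambda_1-\lambda)^2/4]$ is the supremum of the $k$ for which
\begin{equation}\label{gel}
-\Delta V=\lambda V+V^2+k
\end{equation}
has a nonnegative solution.
\end{theorem}

The proof first finds the limiting response to a ghost field, by analytic continuation from $p\le p_c$. A capacity inequality then shows that large clusters touch each other often. It gives both the uniqueness of the giant in (\ref{1b}) and the lower bound in (\ref{1a}). The upper bounds and the second moment follow from an exponentially weighted tree-graph inequality.

\lead{The input at $p_c$.} Let $g(x)\asymp(1+|x|)^{2-d}$ be the Green function of simple random walk, and let $\cK$ be the cluster of the origin in $\Z^d$ at $p_c$. We write $\dist$ for the graph distance along open bonds.

\smallskip
(H1) $P_{p_c}(x\lra y)\asymp g(x-y)$ and $P_{p_c}(|\cK|\ge m)\asymp m^{-1/2}$ \cite{lace}.

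\smallskip
(H2) For each $\rho<1$ there is $c>0$ with $P_{p_c}(x\lra y\text{ in }\Lambda_L)\ge c\,g(x-y)$ for all $x,y\in\Lambda_{\rho L}$. Chatterjee and Hanson deduce this from (H1) \cite[Theorem 2]{CH}.

\smallskip
(H3) There are $a,a',b,q>0$ such that, for each $\epsilon>0$, $L^2P(|\cK|\ge\epsilon bL^4)\to q\,\mathbb N(\text{mass}\ge\epsilon)$. Condition on this event, and divide $\dist$ by $a'L^2$, the counting measure by $bL^4$ and positions by $L$. Then $\cK$ converges in law to $\mathbb N(\,\cdot\mid\text{mass}\ge\epsilon)$ in the rooted Gromov--Hausdorff--Prokhorov topology, with uniform convergence of the embedding. The number of pivotal bonds between $x$ and $y$ is $(a/a')\dist(x,y)+o(L^2)$ uniformly in $x,y\in\cK$, in probability \cite{BH}.

\smallskip
Here $\mathbb N$ is the canonical measure of the continuum random tree with its Brownian embedding. We normalize it as follows, which differs from Ref.~\cite{BH} by a change of units. When $n$ points are integrated against the mass measure, the subtree spanned by them and the root has weight $2^{n-1}$ for each binary shape with labelled leaves. Its edge lengths have Lebesgue measure, and it is embedded by Brownian motion with generator $\Delta$.

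\lead{First estimates.} For $U\subset\Lambda$, $P^U$ denotes percolation on the graph induced on $U$, and we omit $U$ when $U=\Lambda$. The cluster of $x$ is $\cC(x)$, and $\sum_\cC$ runs over all clusters. We put
\begin{align*}
&X(A)=\frac{|A|}{bL^4},\qquad X(x)=X(\cC(x)),\qquad \chi^U(x)=E^U|\cC(x)|,\\
&Z_t=\#\{x:X(x)\ge t\},\qquad Y_h=\sum_x\big(1-e^{-hX(x)}\big).
\end{align*}
Constants $c,C$ never depend on $L$ or $U$, and $L$ is large. We use the BK inequality and the tree-graph bound $E^U|\cC(x)|^n\le(2n-3)!!\,(\max\chi^U)^{2n-1}$ \cite{AN}. We also use $g*g(x)\le C(1+|x|)^{4-d}$, so that $\sum_xg(x)\,g*g(x)<\infty$. For a function $G$ of the partition into clusters, Russo's formula reads
\begin{equation}\label{russo}
\frac{d}{dp}EG=\frac1{1-p}\sum_{\text{bonds }xy}E\big[\nabla_{xy}G;\ \cC(x)\ne\cC(y)\big],
\end{equation}
where $\nabla_{xy}G$ is the change in $G$ when the two clusters merge.

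\begin{lemma}\label{basic}
Fix $\rho<1$ and put $\Lambda'=\Lambda_{\rho L}$. There is an integer $r\le CL^2$ such that, with $\sigma^U(x,y)=P^U(\dist(x,y)\le r)$ and uniformly for bounded $\lambda$,
\begin{align}
&P^U(|\cC(x)|\ge m)\le C(m^{-1/2}+L^{-2}),\qquad \frac d{dp}P(|\cC(x)|\ge m)\le C(1+m^{1/2}L^{-2}),\label{tail}\\
&\sigma^U(x,y)\le Cg(x-y),\qquad \sigma(x,y)\ge cL^{2-d}\ \text{ for }x,y\in\Lambda',\label{short}\\
&P^U(r<\dist(x,y)<\infty)\le CL^{-d}\chi^U(y),\label{long}\\
&\Var Z_t\le C(1+t)L^{d+2}.\label{var}
\end{align}
Only $r$ and the constants in (\ref{short}) depend on $\rho$.
\end{lemma}

\begin{proof}
For (\ref{tail}) we use the exploration arguments of Refs.~\cite{DM,OS}. Explore $\cC(x)$ bond by bond, stopping if $m$ sites are found. This examines $N\le C\min(|\cC(x)|,m)$ bonds. The relative entropy of the exploration at $p_c$ with respect to that at $p$ is at most $C(p-p_c)^2E_{p_c}N\le CL^{-4}m^{1/2}$. It bounds the squared Hellinger distance, so $P^U(|\cC(x)|\ge m)\le Cm^{-1/2}$ for $m\le L^4$. Monotonicity in $m$ gives the first bound. The derivative is the expectation, on this event, of $\sum_e(\omega_e-p)/(p(1-p))$, where $e$ runs over the examined bonds and $\omega_e$ is the state of $e$. By Cauchy--Schwarz it is at most $C(P(|\cC(x)|\ge m)EN)^{1/2}$, which gives the second bound.

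If $p'<p''$, thinning from $p''$ to $p'$ preserves a path of at most $r$ bonds with probability at least $(p'/p'')^r$. It is therefore enough to prove (\ref{short}) at $p_c$, where the upper bound is (H1). Counting the sites of a geodesic and using BK,
\[
P_{p_c}(r<\dist(x,y)<\infty)\le Cr^{-1}g*g(x-y)\le Cr^{-1}L^2g(x-y).
\]
The lower bound follows from (H2) if $r$ is a large multiple of $L^2$. We also take $r\ge d\lceil L^2\rceil$.

A geodesic from $x$ to $y$ longer than $r$ can be cut in $\lceil L^2\rceil^d$ ways into $d$ pieces of length at most $\lceil L^2\rceil$ and a last piece ending at $y$ (compare Ref.~\cite{HN}). Let $g_L$ be $g$ restricted to $\|x\|_\infty\le L$. By BK, the left side of (\ref{long}) is at most $CL^{-2d}\|g_L^{*d}\|_\infty\chi^U(y)$. Young's inequality gives $\|g_L^{*d}\|_\infty\le\|g_L\|_{d/(d-1)}^d\le CL^d$.

For (\ref{var}) let $m=\lceil tbL^4\rceil$. A tree with at least two bonds splits into two bond-disjoint subtrees, each with at least a third of the bonds. Split a spanning tree of each cluster repeatedly until all pieces have at most $3m$ bonds, and assign each site to one piece containing it. Each piece is a whole spanning tree or has at least $m$ bonds. If $x$ and $y$ are counted by $Z_t$ and assigned to different pieces, then $\{X(x)\ge t\}$ and $\{X(y)\ge t\}$ occur disjointly. Hence $EZ_t^2\le(EZ_t)^2+(3m+1)EZ_t$, and (\ref{tail}) concludes.
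\end{proof}

\lead{The limiting equations.} For $\lambda<\lambda_1$ put $G_\lambda=(-\Delta-\lambda)^{-1}$ and
\begin{equation}\label{rec}
m_1=G_\lambda1,\qquad m_n=G_\lambda\sum_{j=1}^{n-1}\binom nj m_jm_{n-j}.
\end{equation}
The next lemma collects facts of a standard kind (see Ref.~\cite{BCMR} for problems like (\ref{gel})).

\begin{lemma}\label{pde}
(i) For $h>0$ the equation $-\Delta v=\lambda v-v^2+h$ has a unique nonnegative solution $v_{\lambda,h}$. It is real analytic in $(\lambda,h)$ and tends uniformly to $u_\lambda$ as $h\downarrow0$. For $\lambda\neq\lambda_1$ it extends analytically to $h=0$, with derivative $(-\Delta-\lambda+2u_\lambda)^{-1}1$. For $\lambda<\lambda_1$ its Taylor series there is $-\sum_n(-h)^nm_n/n!$.

(ii) For $\lambda<\lambda_1$, both $\sum_nk^n\|m_n\|_\infty/n!$ and $\sum_nk^n\|m_n\|_1/n!$ have radius of convergence $\kappa(\lambda)$. The function $\kappa$ is continuous, and $0<\kappa(\lambda)\le(\lambda_1-\lambda)^2/4$.
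\end{lemma}

\begin{proof}
By odd reflection, $G_\lambda$ maps $L^\infty$ boundedly into the Lipschitz functions. It preserves positivity. Let $\varphi>0$ be the lowest eigenfunction of $-\Delta$, with $\int\varphi=1$.

(i) Let $h\ge0$. A large constant is a supersolution. Zero is a subsolution, and so is a small multiple of $\varphi$ if $\lambda>\lambda_1$. This gives existence. If $v\ge0$ is a nonzero solution, testing against the lowest eigenfunction of $-\Delta-\lambda+v$ shows that this operator is nonnegative. So $-\Delta-\lambda+v+\tilde v$ is strictly positive for any two such solutions. It annihilates $v-\tilde v$, which gives uniqueness, and for $\tilde v=v$ it is the linearized operator. If $h=0$ and $\lambda\le\lambda_1$, testing against $\varphi$ gives $v=0$. Compactness and uniqueness give continuity in $(\lambda,h)$ and the limit as $h\downarrow0$. The analytic implicit function theorem gives the remaining claims.

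(ii) Inside its radius of uniform convergence, $\sum_nk^nm_n/n!$ solves (\ref{gel}). Conversely, by induction, every nonnegative supersolution of (\ref{gel}) bounds all the partial sums. So the first radius is $\kappa(\lambda)$, and it is positive by (i). By (\ref{rec}), the Lipschitz constant of $m_n/n!$ is at most $(\kappa-o(1))^{-n}$. The inequality $\|f\|_\infty^{d+1}\le C\|f\|_1\mathrm{Lip}(f)^d$ then shows that the second radius is no larger than the first.

Testing (\ref{gel}) against $\varphi$ gives $(\lambda_1-\lambda)s\ge s^2+k$ for $s=\int V\varphi$, hence the upper bound. Clearly $\kappa$ is nonincreasing. If $V$ solves (\ref{gel}) and $\theta=1-\epsilon/(2\sqrt k)\in(0,1)$, then $\theta V$ is a supersolution for $(\lambda+\epsilon,\theta^2k)$, because $V^2+k\ge2\sqrt k\,V$. Thus $\sqrt{\kappa(\lambda+\epsilon)}\ge\sqrt{\kappa(\lambda)}-\epsilon/2$.
\end{proof}

\begin{lemma}\label{mag}
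Let $\lambda\in\mathbb R$ and $h>0$. If $x_L\in\Lambda$ and $x_L/L\to\xi\in\bar Q$, then
\begin{equation}\label{state}
L^2E\big[1-e^{-hX(x_L)}\big]\to q\,v_{\lambda,h}(\xi).
\end{equation}
Moreover, in mean square,
\begin{equation}\label{lln}
L^{2-d}Y_h\to q\int_Qv_{\lambda,h},\qquad L^{2-d}\partial_hY_h\to q\int_Q\partial_hv_{\lambda,h}.
\end{equation}
\end{lemma}

\begin{proof}
First let $\lambda\le0$. We claim that
\begin{equation}\label{mom}
L^2EX(x_L)^n\to q\,m_n(\xi)\qquad(n\ge1).
\end{equation}
Root $\cK$ at $x_L$. We obtain $\cC(x_L)$ from $\cK$ by removing the sites outside $\Lambda$ and deleting each bond with probability $a|\lambda|/L^2$. The tree-graph bound and (H1) give $L^2EX(x_L)^n\le C^nn!$. By (H1) and Cauchy--Schwarz, the event $X(\cK)\notin[\epsilon,1/\epsilon]$ therefore contributes at most $C_n\epsilon^{1/4}$ to (\ref{mom}).

On the complement, $X(x_L)^n$ equals $X(\cK)^n$ times the probability that $n$ independent uniform sites $y_i$ of $\cK$ all lie in $\cC(x_L)$. By Skorokhod's theorem we may take the convergence in (H3), together with these sites, to be almost sure. Let $\ell$ be the length of the limiting subtree spanned by them and the root. Its Brownian image, started at $\xi$, almost surely either leaves $\bar Q$ or lies in $Q$.

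In the first case some $y_i$ is eventually outside $\cC(x_L)$. Indeed an open path from $x_L$ to $y_i$ corresponds to a chain with steps $o(1)$ in the limiting tree. Such a chain passes within $o(1)$ of every point of the arc between its ends.

In the second case fix geodesics from $x_L$ to the $y_i$. They stay at distance of order $L$ from the boundary. The length of a finite tree is a continuous function of the distances between its leaves, so the geodesics contain $(a\ell+o(1))L^2$ bridges of $\cK$ in all. Each of these must survive, which has probability $e^{\lambda\ell}+o(1)$. Every other bond of the geodesics lies in a 2-edge-connected component of $\cK$. By (H3) these components have diameter $o(L^2)$ for $\dist$. A shortest cycle through such a bond has length at most twice this diameter plus one, so it has length $o(L^2)$ and lies in $\Lambda$. The probability that some bond of the geodesics is deleted together with another bond of its cycle is $O(L^2)\,o(L^2)\,O(L^{-4})\to0$. So all $y_i$ lie in $\cC(x_L)$ with probability $e^{\lambda\ell}+o(1)$.

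Under $\mathbb N$ each edge of the subtree now contributes the kernel $G_\lambda$, and summing over shapes gives (\ref{rec}). This proves (\ref{mom}). Summing the moment series gives (\ref{state}) for small $h$. By (\ref{tail}), the left side of (\ref{state}) is locally bounded in $\mathrm{Re}\,h>0$, uniformly in $L$. Vitali's theorem extends (\ref{state}) to all $h>0$.

Now fix $h>0$ and let $\lambda$ be complex, with bounded real part and $|\mathrm{Im}\,\lambda|\le\delta$. We compare complex and real cluster weights, as in Ref.~\cite{K}. We have $s=|p|+|1-p|\le1+C\delta^2L^{-4}$ and $\tilde p=|p|/s=p_c+O(L^{-2})$. The event $\cC(x)=A$ involves at most $C|A|$ bonds, so for small $\delta=\delta(h)$,
\[
|P_p^U(\cC(x)=A)|\le s^{C|A|}P^U_{\tilde p}(\cC(x)=A)\le e^{hX(A)/2}P^U_{\tilde p}(\cC(x)=A).
\]
Put $M^U(x)=E^U[1-e^{-hX(x)}]$, a polynomial in $p$. Formula (\ref{russo}) gives the identity
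\[
(1-p)\,\partial_pM^U(x)=\sum_AP_p^U(\cC(x)=A)\,e^{-hX(A)}\sum_{y\in A,\ z\in U\setminus A,\ y\sim z}M^{U\setminus A}(z),
\]
which remains true for complex $p$. By (\ref{tail}), $E^U_{\tilde p}[|\cC(x)|e^{-hX(x)/2}]\le C_hL^2$. Hence
\[
|\partial_\lambda M^U(x)|\le C_h\max_{U',z}|M^{U'}(z)|.
\]
On the real axis the maximum is at most $C_hL^{-2}$, again by (\ref{tail}). Gronwall's inequality along vertical segments shows that $L^2M(x_L)$ is bounded on the whole rectangle. It converges for real $\lambda\le0$, so Vitali's theorem and Lemma~\ref{pde} give (\ref{state}) for all real $\lambda$.

By Cauchy's formula the derivatives in $h$ converge too. Thus the expectations in (\ref{lln}) converge. Both sums have the form $\int_0^\infty f'(t)Z_t\,dt$, with $f(t)=1-e^{-ht}$ or $te^{-ht}$. By (\ref{var}) their standard deviations are at most $C_hL^{(d+2)/2}=o(L^{d-2})$.
\end{proof}

\lead{Contacts between large clusters.} Let $\capa A$ be the random walk capacity of $A\cap\Lambda'$. It is the largest mass of a measure $e_A$ on $A\cap\Lambda'$ with $g*e_A\le1$ everywhere. It increases with $A$, and its variational characterization gives
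\begin{equation}\label{cap}
|A\cap\Lambda'|^2\le\cE(A)\capa A,\qquad\text{where }\ \cE(A)=\sum_{x,y\in A}g(x-y).
\end{equation}
Capacities of high-dimensional clusters are also used in Ref.~\cite{capac}.

Let $J(x)$ count the open bonds whose nearer end is within $\dist$ at most $r$ of $x$, and whose removal separates from $x$ at least $bL^4$ sites of $\cC(x)$. Such bonds at equal distance from $x$ cut off disjoint sets, so
\begin{equation}\label{J}
J(x)\le(r+1)X(x).
\end{equation}

\begin{lemma}\label{glue}
Let $\cF,\cF'$ be families of sets $A\subset\Lambda$ with $X(A)\ge1$, closed under taking supersets. Let $\cT_{xy}$ be the event that $\cC(x)\in\cF$, $\cC(y)\in\cF'$ and $\cC(x)\ne\cC(y)$. Then, summing on the left over pairs of distinct clusters,
\[
E\sum_{A\in\cF,\ B\in\cF'}\capa A\,\capa B\le CL^{d-2}\sum_{x\sim y}E\big[1+J(x);\ \cT_{xy}\big].
\]
The constant does not depend on $\cF,\cF'$ and is uniform for bounded $\lambda$.
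\end{lemma}

\begin{proof}
Fix disjoint sets $A,B$. Cut a path from $A$ to $B$ at its first visit $y$ to $B$, and at its last visit $w$ to $A$ before that. For $w_0\in A\cap\Lambda'$ and $y_0\in B\cap\Lambda'$, (\ref{short}) and BK give
\[
cL^{2-d}\le\sum_{w\in A,\,y\in B}g(w_0-w)\Big[\mathbf 1_{w\sim y}+\sum_{z\sim w,\ x\sim y}\sigma^{\Lambda\setminus(A\cup B)}(z,x)\Big]g(y-y_0).
\]
Integrating against $e_A(w_0)e_B(y_0)$, we find that $cL^{2-d}\capa A\capa B$ is at most the sum of the bracket over $w\in A$ and $y\in B$. Multiply by the probability that $A$ and $B$ are clusters, and sum over $A\in\cF$, $B\in\cF'$.

The first term gives $\sum_{w\sim y}P(\cT_{wy})$. The second gives the expected number of quadruples with $w\sim z$, $\dist(z,x)\le r$ and $x\sim y$, for which $\cC(w)\in\cF$, $\cC(x)$ and $\cC(y)\in\cF'$ are three distinct clusters. Open the bond $wz$, which changes the probability by the factor $p/(1-p)$. In the new configuration $\cT_{xy}$ holds, and $wz$ is counted by $J(x)$, with nearer end $z$. For each quadruple this map is injective, and the lemma follows.
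\end{proof}

\lead{The largest cluster above $\lambda_1$.} We prove (\ref{1b}), in fact for every $\lambda$. Let $t\ge1$, call a set large if $X\ge t$, and let $\cF=\cF'$ be the family of large sets. We need three estimates.

The first is a two-arm bound in the manner of Ref.~\cite{AKN}. Put $n=tbL^4$, $f(s)=1-e^{-s/n}$ and $\tilde f(s)=f(s)/s$. Apply (\ref{russo}) to $G=\sum_\cC f(|\cC|)=\sum_x\tilde f(|\cC(x)|)$. Merging clusters of sizes $s,s'$ lowers $G$ by $f(s)f(s')$. Since $|\tilde f'(s)|\le\min(n^{-2},s^{-2})$, (\ref{tail}) gives
\begin{equation}\label{two}
\sum_{x\sim y}P(\cT_{xy})\le-C\frac{d}{dp}EG\le CL^d\sum_{m\ge1}\frac{1+m^{1/2}L^{-2}}{\max(n,m)^2}\le Ct^{-1/2}L^{d-4}.
\end{equation}

The second is $EJ(x)^2\le CL^2$. Take two bonds counted by $J(x)$, with nearer ends $z,z'$. The sets they cut off are nested or disjoint. If the second is contained in the first, there are disjoint occurrences of $\dist(x,z)\le r$, $\dist(z,z')\le r$ and $X(z')\ge1$. By BK, (\ref{tail}) and (\ref{short}), such pairs contribute at most $C(L^2)^2L^{-2}$. If the sets are disjoint, there are paths of length at most $r$ from some site to $x$, $z$ and $z'$, occurring disjointly from each other and from $X(z)\ge1$ and $X(z')\ge1$. These pairs contribute at most $C(L^2)^3L^{-4}$.

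Conditioning on the cluster of $x$ and using (\ref{tail}), we deduce $E[(1+J(x))^2;\cT_{xy}]\le C$. Lemma~\ref{glue}, Cauchy--Schwarz and (\ref{two}) now give
\begin{equation}\label{pairs}
E\sum_{A\ne B\text{ large clusters}}\capa A\,\capa B\le Ct^{-1/4}L^{2d-4}.
\end{equation}

The third estimate is
\begin{equation}\label{energy}
E\sum_{\cC:X(\cC)\ge1}\cE(\cC)=\sum_{x,y}g(x-y)\,P(x\lra y,\ X(x)\ge1)\le CL^{d-2}.
\end{equation}
By (\ref{tail}) and (\ref{var}), $\sum_y\chi(y)\le CL^{d+2}+EZ_1^2\le CL^{2d-4}$. So (\ref{long}) handles the part with $\dist(x,y)>r$. For the rest, mark each site independently with probability $1/(bL^4)$. A cluster with $X\ge1$ contains a mark with probability at least $1/2$, while a given site is connected to a mark with probability at most $CL^{-2}$. Following a path from a mark to a geodesic, BK gives
\[
P(\dist(x,y)\le r,\ X(x)\ge1)\le CL^{-2}g*g(x-y).
\]
This proves (\ref{energy}).

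Let $A_*$ be a large cluster of maximal capacity, if there is one, and let $\Sigma$ be the total capacity of the other large clusters. Then $\Sigma^2$ is at most the sum in (\ref{pairs}). By (\ref{cap}), (\ref{energy}) and Cauchy--Schwarz,
\[
E\sum_{A\ne A_*\text{ large}}|A\cap\Lambda'|\le\big(CL^{d-2}E\Sigma\big)^{1/2}\le C_\rho t^{-1/16}L^{d-2}.
\]
By (\ref{tail}), large clusters have on average at most $C(1-\rho)L^{d-2}$ sites outside $\Lambda'$, with $C$ independent of $\rho$. Also $|\cC_1|\le Z_t+tbL^4$. Letting $t\to\infty$ and then $\rho\to1$, we find
\[
\epsilon(t):=\limsup_{L}L^{2-d}E\big|Z_t-|\cC_1|\big|\to0\qquad(t\to\infty).
\]
The quantity under the limsup is at most $C(1+t^{-1/2})$ for all $t>0$. Since $Y_h=\int_0^\infty he^{-ht}Z_t\,dt$, we get
\[
\limsup_LL^{2-d}E\big|Y_h-|\cC_1|\big|\le\int_0^\infty he^{-ht}\epsilon(t)\,dt\to0\qquad(h\downarrow0).
\]
With (\ref{lln}) and Lemma~\ref{pde}, this proves (\ref{1b}).

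\lead{Exponential moments.} For $k\ge0$ put
\[
\tau_k(x,y)=E^U\big[e^{kX(x)};\ x\lra y\big],\qquad \Xi^U(k)=L^{-2}\max_x\sum_y\tau_k(x,y).
\]

\begin{lemma}\label{expo}
Fix $\lambda$. There are $c_0,K_0>0$ such that the following hold for all $U\subset\Lambda$.

(i) If $K\ge K_0$, $h=bK^{-3}$ and $E^UY_h\le c_0K^{-2}L^{d-2}$, then $\Xi^U(0)\le K$.

(ii) For $k'\ge k$, $\ \Xi^U(k')^{-2}\ge\Xi^U(k)^{-2}-2(k'-k)/b$.

(iii) If $\Xi^U(k)\le K$ then, with $X=X(\cC)$ and $C=C(K,k)$,
\begin{equation}\label{tilt}
E^U\sum_\cC X^2e^{kX}\le CL^{d-6},\qquad E^U\sum_\cC Xe^{kX}\cE(\cC)\le CL^{d-2}.
\end{equation}
\end{lemma}

\begin{proof}
(i) At $p_c$ we have $\max\chi^U\le CL^2$. If the claim fails, there is thus $p'\in(p_c,p)$ at which $\max\chi^U=KL^2$. We work at $p'$, where $E^UY_h$ is no larger. Use $s\le n(1-e^{-s/n})+s^2/n$ with $n=K^3L^4$, and the tree-graph bound $E^U|\cC(y)|^2\le K^3L^6$. This gives $\sum_y\chi^U(y)\le(c_0K+C)L^{d+2}$. On the other hand, (\ref{short}) and (\ref{long}) give $KL^2\le CL^2+CL^{-d}\sum_y\chi^U(y)$. For small $c_0$ and large $K$ these are incompatible.

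(ii) We use the functional BK inequality \cite{GR}. If $f_1,f_2,f_3$ are nonnegative increasing functions of the set $\omega$ of open bonds, then
\[
E\max_{\omega=\omega_1\sqcup\omega_2\sqcup\omega_3}f_1(\omega_1)f_2(\omega_2)f_3(\omega_3)\le Ef_1\,Ef_2\,Ef_3 .
\]
If $x,y,z$ lie in one cluster, split a spanning tree of it at their branch point $w$. This gives three bond-disjoint subtrees, which cover the cluster and join $w$ to $x$, $y$ and $z$ respectively. Hence
\begin{equation}\label{tree}
E^U\big[e^{kX(x)};\ y,z\in\cC(x)\big]\le\sum_w\tau_k(x,w)\tau_k(w,y)\tau_k(w,z).
\end{equation}
Summing over $z$ gives $\partial_k\tau_k(x,y)\le b^{-1}L^{-2}\,\Xi^U\sum_w\tau_k(x,w)\tau_k(w,y)$. Summing over $y$ gives $\partial_k\Xi^U\le(\Xi^U)^3/b$ almost everywhere, which is (ii).

(iii) The first bound is immediate. Put $\Gamma(k)=\max_{x,y}\tau_k(x,y)/g(x-y)$. By (\ref{short}) and (\ref{long}), $\Gamma(0)\le C(1+K)$. In the bound on $\partial_k\tau_k$, one of $|x-w|$ and $|w-y|$ is at least $|x-y|/2$. Hence $\Gamma'\le CK^2\Gamma$ on $[0,k]$, and $\tau_k(x,y)\le Cg(x-y)$. Multiply (\ref{tree}) by $g(x-y)/(bL^4)$ and sum over $x,y,z$. The result is at most $CL^{-2}\sum_{x,y}g(x-y)\,g*g(x-y)\le CL^{d-2}$.
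\end{proof}

\lead{The largest cluster below $\lambda_1$: upper bound.} Let $\lambda<\lambda_1$ and $\kappa=\kappa(\lambda)$. By Lemma~\ref{pde}, $\int v_{\lambda,h}=O(h)$. So (\ref{lln}) and Lemma~\ref{expo}(i), with $K$ large, show that $\Xi(0)$ stays bounded. By Lemma~\ref{expo}(ii),
\[
k_*=\sup\{k:\limsup_L\Xi(k)<\infty\}>0.
\]
The left side of (\ref{state}) is then locally bounded in $\mathrm{Re}\,h>-k_*$, and by Vitali's theorem it converges there. In particular (\ref{mom}) holds for all $\lambda<\lambda_1$. Since the sites $x_L$ are arbitrary, for $k<\min(k_*,\kappa)$ we get
\[
\limsup_L\Xi(k)\le bq\sum_{n\ge0}\|m_{n+1}\|_\infty k^n/n! .
\]
If $k_*<\kappa$, the right side stays bounded as $k\uparrow k_*$. Lemma~\ref{expo}(ii) then bounds $\Xi$ beyond $k_*$, a contradiction. So (\ref{tilt}) holds in $\Lambda$ for every $k<\kappa$. It gives $P(X(\cC_1)\ge t)\le C_kL^{d-6}e^{-kt}$ for $t\ge1$, which is the upper bound in (\ref{1a}).

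\lead{The largest cluster below $\lambda_1$: lower bound.} We take clusters with $X$ above a large constant $T$, and merge them repeatedly in pairs while raising $p$ slightly.

Fix a small $\eta>0$ and put $\alpha=\kappa+11\eta$. By continuity, choose $\rho<1$ and $\lambda'<\lambda$ such that $\kappa'=\rho^{-4}\kappa(\rho^2\lambda')$ is within $\eta$ of $\kappa$. Constants may depend on these choices, but not on $T$ or $n$. Put $\gamma=e^{-3\eta T}$, $t_n=nT+1$ and
\[
\cF_n=\{A:X(A)\ge t_n,\ \capa A\ge\gamma L^4\},\qquad W_n=\sum_{\cC\in\cF_n}X(\cC)^2 .
\]
The variable $W_n$ increases when bonds are opened. Let $\phi_n$ be the value of $L^{6-d}EW_n$ in the direction $\mu_n=\lambda-(\lambda-\lambda')/n$.

We first show that there are arbitrarily large $T$ for which, for all large $L$,
\begin{equation}\label{base}
\phi_1\ge e^{-(\kappa+3\eta)T}.
\end{equation}
By monotonicity we may use percolation on $\Lambda'$. This is a box of side $\rho L$, for which the direction is $\rho^2\lambda'$. By (\ref{mom}) and Lemma~\ref{pde}(ii), the measures $L^{6-d}E^{\Lambda'}\sum_\cC X^2\delta_X$ converge in moments, and hence weakly. The limit has finite exponential moments of order $k<\kappa'$ and infinite ones of order $k>\kappa'$. So it gives $(T+1,\infty)$ mass at least $e^{-(\kappa'+\eta)T}$ for arbitrarily large $T$.

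If a cluster in $\Lambda'$ has capacity below $\gamma L^4$, then $X^2\le C\gamma L^{-4}\cE(\cC)$ by (\ref{cap}). By (\ref{tilt}) in $\Lambda'$ with $k=\kappa'-\eta$, such clusters account for at most $C\gamma e^{-kT}=Ce^{-(\kappa'+2\eta)T}$ of this mass. This proves (\ref{base}).

Let $n_L=\lfloor(1-\eta)(d-6)\ln L/(\alpha T)\rfloor$, and call $n\le n_L$ good if $\phi_n\ge e^{-\alpha nT}$. Take a good $n$ and any direction in $[\mu_n,\lambda]$. Then $EW_n\ge L^{\eta(d-6)}$. By (\ref{tilt}) in the direction $\lambda$ and monotonicity, for $T$ large,
\[
E\sum_{\cC:X>t_n^2}X^4\le CL^{d-6}e^{-ct_n^2}\le EW_n/100 .
\]
Given that $A$ is a cluster, the other clusters contribute at most $EW_n$ to $W_n$ on average. Hence, uniformly in $n$,
\begin{equation}\label{conc}
\Var W_n\le E\sum_{\cC\in\cF_n}X^4\le(t_n^4+1)EW_n=o\big((EW_n)^2\big).
\end{equation}
So with probability at least $3/4$ we have $W_n\ge EW_n/2$, and clusters with $X>t_n^2$ contribute at most $EW_n/4$. There are then at least $EW_n/(4t_n^4)\ge2$ clusters in $\cF_n$.

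Let $2\le n\le n_L$, and suppose that $i=\lfloor n/2\rfloor$ and $j=\lceil n/2\rceil$ are good. In any direction $\mu\in[\mu_{n-1},\mu_n]$, the last event holds for both $i$ and $j$ with probability at least $1/2$. The expected number of pairs of distinct clusters in $\cF_i\times\cF_j$ is thus at least $cL^{2d-12}t_n^{-8}\phi_i\phi_j$. Lemma~\ref{glue} for these two families and (\ref{J}) give
\[
\sum_{x\sim y}E[X(x);\ \cT_{xy}]\ge cL^{d-4}\gamma^2t_n^{-8}\phi_i\phi_j .
\]
Apply (\ref{russo}) to
\[
G=\sum_\cC X(\cC)\,(X(\cC)-t_n)_+\,\mathbf 1(\capa\cC\ge\gamma L^4),\qquad 0\le G\le W_n .
\]
Merging never lowers $G$. On $\cT_{xy}$ it raises $G$ by at least $X(x)$, because $t_i+t_j=t_n+1$. Between $\mu_{n-1}$ and $\mu_n$ the value of $p$ grows by at least $cn^{-2}L^{-2}$. Integrating, we obtain for $T$ large
\[
\phi_n\ge c\gamma^2n^{-2}t_n^{-8}\phi_i\phi_j\ge e^{-7\eta T}n^{-10}\phi_i\phi_j .
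\]
Put $\ell_1=0$ and $\ell_n=\ell_i+\ell_j+10\ln n$. Then $\ell_n\le10\sum_{2^s\le n}2^s\ln(2n/2^s)\le Cn$, so $\ell_n\le\eta nT$ for $T$ large. Starting from (\ref{base}), induction shows that every $n\le n_L$ satisfies
\[
\phi_n\ge\exp\big[-(\kappa+3\eta)nT-7\eta(n-1)T-\ell_n\big]
\]
and is therefore good. By (\ref{conc}) in the direction $\lambda$, $W_{n_L}>0$ with probability tending to one. On this event $X(\cC_1)\ge n_LT$. Letting $\eta\to0$ completes the proof of (\ref{1a}).

\lead{The other clusters and the second moment.} Suppose that $\Xi^U(0)\le K$. By Lemma~\ref{expo}(ii), (\ref{tilt}) holds with $k=b/(4K^2)$. Hence, uniformly over such $U$,
\begin{equation}\label{sub}
E^U\sum_\cC|\cC|^3\le C_KL^{d+6},\qquad P^U\big(\max_\cC|\cC|>C_KL^4\ln L\big)\to0 .
\end{equation}
For $\lambda<\lambda_1$ this applies to $U=\Lambda$. For $\lambda>\lambda_1$ we show that it applies to the complement of the giant.

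Let $\Theta=q\int u_\lambda>0$, fix $K$ large, and put $h=bK^{-3}$. By Lemmas~\ref{pde} and~\ref{mag}, $EY_h\le(\Theta+CK^{-3})L^{d-2}$ for large $L$, with $C$ independent of $K$. Call a set $S$ huge if $|S|\ge(\Theta-K^{-3})L^{d-2}$, and let $w(S)$ be the probability that $S$ is a cluster. A huge cluster contributes at least $(\Theta-2K^{-3})L^{d-2}$ to $Y_h$. So the number $N$ of huge clusters has $EN^2\le C$, and $\sum_{S\text{ huge}}w(S)=EN\le C$.

Given that a huge set $S$ is a cluster, the rest of the configuration has law $P^{\Lambda\setminus S}$, and
\[
E^{\Lambda\setminus S}Y_h\le CK^{-3}L^{d-2}+E\big[\,|Y_h-EY_h|\ \big|\ S\text{ is a cluster}\big].
\]
The last term, summed over huge $S$ with the weights $w(S)$, equals $E[N|Y_h-EY_h|]$. This is $o(L^{d-2})$ by (\ref{lln}). Choose $K$ with $CK^{-3}\le c_0K^{-2}/2$. By Markov's inequality and Lemma~\ref{expo}(i), $\Xi^{\Lambda\setminus S}(0)\le K$ for all huge $S$ outside a family of total weight $o(1)$. By (\ref{1b}), $\cC_1$ is huge with probability tending to one. Summing (\ref{sub}) with the weights $w(S)$ proves (\ref{1c}), and shows that $L^{-d-6}\sum_{i\ge2}|\cC_i|^3$ is tight.

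This tightness now holds for every $\lambda\ne\lambda_1$. For any $h>0$,
\[
bL^{2-d}\partial_hY_h=L^{-d-2}\sum_{i\ge1}|\cC_i|^2e^{-hX(\cC_i)},
\]
and the term $i=1$ is at most $C_hL^{6-d}$. Therefore
\[
\Big|\frac{\chi_L}{L^2}-bL^{2-d}\partial_hY_h\Big|\le C_hL^{6-d}+\frac hb\,L^{-d-6}\sum_{i\ge2}|\cC_i|^3 .
\]
Let $L\to\infty$ using (\ref{lln}), and then $h\downarrow0$ using Lemma~\ref{pde}(i). This gives (\ref{1d}) and completes the proof of the theorem.\qed

\vspace{1cm}
\noindent Conclusion:

\medskip
In seven dimensions with free boundaries, $D'=2$ in every direction $\lambda\ne\lambda_1$. The largest cluster has $D=4$, with exactly one factor $\ln L$, below $p_c$, at $p_c$, and also above $p_c$ as long as $(p-p_c)L^2$ is a constant smaller than $7\pi^2ap_c$. For larger constants it has $D=5$. The amplitudes depend on the lattice only through $a$, $b$ and $q$. The local exponent of $L^4\ln L$ is $4+1/\ln L$, about $4.3$ at $L=33$, which may account for the value $4.2$ of Ref.~\cite{Z}. That comparison relies on universality and on the boundary conditions of the simulation. We have not treated site percolation, and for nearest-neighbour bonds in $d=7$ the theorem remains conditional on (H1)--(H3). On the line $\lambda=\lambda_1$ our arguments give only $L^4\ln L\ll|\cC_1|\ll L^{d-2}$.

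\begin{thebibliography}{99}\small
\bibitem{Z} L. Zekri, Percolation and finite size scaling in seven dimensions, arXiv:cond-mat/0406322.
\bibitem{A} M. Aizenman, Nucl. Phys. B 485 (1997) 551.
\bibitem{HH} M. Heydenreich and R. van der Hofstad, Commun. Math. Phys. 270 (2007) 335; Probab. Theory Relat. Fields 149 (2011) 397.
\bibitem{BN} A. Blanc-Renaudie and A. Nachmias, Critical percolation on the discrete torus in high dimensions, arXiv:2512.19672.
\bibitem{KB} R. Kenna and B. Berche, Universal finite-size scaling for percolation theory in high dimensions, arXiv:1606.00315; T. Ellis, R. Kenna and B. Berche, arXiv:2306.13409.
\bibitem{GHL} C. Gu, T. Hutchcroft and X. Li, Diffusivity and metric exponents for slightly supercritical percolation in high dimensions, arXiv:2611.30115.
\bibitem{BH} A. Blanc-Renaudie and T. Hutchcroft, Super-Brownian limits and the $k$-point function for high-dimensional percolation, arXiv:2607.22387.
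\bibitem{CCHS} S. Chatterjee, P. Chinmay, J. Hanson and P. Sosoe, Convergence of $k$-point functions in high dimensional percolation, arXiv:2604.08462.
\bibitem{lace} T. Hara and G. Slade, Commun. Math. Phys. 128 (1990) 333; D. J. Barsky and M. Aizenman, Ann. Probab. 19 (1991) 1520; T. Hara, R. van der Hofstad and G. Slade, Ann. Probab. 31 (2003) 349; T. Hara, Ann. Probab. 36 (2008) 530.
\bibitem{CH} S. Chatterjee and J. Hanson, Restricted percolation critical exponents in high dimensions, Commun. Pure Appl. Math. 73 (2020) 2370, arXiv:1810.03750.
\bibitem{AN} M. Aizenman and C. M. Newman, J. Stat. Phys. 36 (1984) 107.
\bibitem{DM} V. Dewan and S. Muirhead, Probab. Theory Relat. Fields 185 (2023) 41; T. Hutchcroft, J. Stat. Phys. 189 (2022) 6.
\bibitem{OS} R. O'Donnell and R. A. Servedio, SIAM J. Comput. 37 (2007) 827.
\bibitem{HN} R. van der Hofstad and A. Nachmias, J. Eur. Math. Soc. 19 (2017) 725.
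\bibitem{BCMR} H. Brezis, T. Cazenave, Y. Martel and A. Ramiandrisoa, Adv. Differential Equations 1 (1996) 73.
\bibitem{K} H. Kesten, J. Stat. Phys. 25 (1981) 717.
\bibitem{capac} Slightly supercritical one-arm for Bernoulli percolation in high dimensions, arXiv:2612.24361; The minimal spanning forest is disconnected in high dimensions, arXiv:2612.09960.
\bibitem{AKN} M. Aizenman, H. Kesten and C. M. Newman, Commun. Math. Phys. 111 (1987) 505; T. Hutchcroft, Ann. Probab. 48 (2020) 1352.
\bibitem{GR} L. Goldstein and Y. Rinott, J. Theor. Probab. 20 (2007) 275, arXiv:1508.07267.
\end{thebibliography}
\end{document}
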